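\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\G}{\mathsf{G}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tail}{\mathcal{A}^{\infty}}
\newcommand{\ei}{\eta_{\infty}}
\newcommand{\oo}{\mathbf{o}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{thmA}{Theorem \ref{thm:A}}
\newtheorem*{thmB}{Theorem \ref{thm:B}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Limit Configurations and the Poisson Boundary\\ of Lamplighter Random Walks}
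\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The aim of this paper is to identify the Poisson boundary of lamplighter random walks
with no assumption on the geometry of the base or on moments, and, for walks which
switch lamps locally, with no assumption on entropy either.

A \textit{lamplighter random walk (LRW)} $Z_n=(\eta_n,X_n)$ consists of a random walk
$(X_n)$ on a base $\G$ and a configuration $\eta_n$ of lamps, one at each point of $\G$,
which the walker modifies on the way. When every lamp is modified only finitely often,
a \textit{limit configuration} $\ei$ is left behind. The basic question is whether $\ei$
records everything about the walk at infinity, that is, whether it is the
\textit{Poisson boundary}.

The main theorem of {\sc Sava}~\cite[Section 4.2]{Sava} concerns irreducible walks with
finite first moment on $\Z_2\wr\G$, where $\G$ is a transitive graph which has a suitable
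geometric boundary, thin strips and half-spaces. It identifies the Poisson boundary with
the pair formed by $\ei$ and the limit point of $(X_n)$. We prove that $\ei$ alone
suffices, on every transitive graph and every countable group, under much weaker hypotheses.

\section*{Overview}

\textit{Section 1} describes the setting. The base $\G$ is a locally finite graph with a
transitive group of automorphisms, which need not be discrete or unimodular, or else a
countable group. The lamps take values in a countable group $A$, and $\nu_\infty$ is the
law of $\ei$. We use two conditions: (A1) the lamps stabilize almost surely, and (A2) the
walk can reach two different states with the same position in $\G$. The second one holds
for all irreducible walks with non-trivial $A$. \textit{Section 2} contains two tools,
and in \textit{Section 3} we prove the first main result.

\begin{thmA}
Let $(Z_n)$ be a homogeneous random walk on $A\wr\G$ with finite entropy, which satisfies
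(A1) and (A2). Then $(A^{\G},\nu_\infty)$ is the Poisson boundary of $(Z_n)$.
\end{thmA}

Without moments, a single step may light a huge number of lamps far away, so the lit lamps
need not show where the walker has been. We look instead at the lamps which are hard to
predict when $\ei$ is read in a random order. Finite entropy forces these to be few.

In \textit{Section 4} the base is a group, and the walk is \textit{local}: a step alters
lamps only near its two endpoints, by values from a finite set. The Switch-Walk-Switch and
Walk or Switch walks on $\Z_2\wr\G$ are local, whatever the law of the base step.

\begin{thmB}
Let $\G$ be a countable group and $A$ a countable abelian group. Let $(Z_n)$ be a local
random walk on $A\wr\G$ which satisfies (A2), with $(X_n)$ transient. Then
$(A^{\G},\nu_\infty)$ is the Poisson boundary of $(Z_n)$.
\end{thmB}

Here the entropy may be infinite. As an application, the exchangeable $\sigma$-algebra of
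\textit{every} transient random walk on a countable group is generated by the occupation
numbers (Corollary \ref{cor:exch}). \textit{Section 5} lists some open problems.

We end the overview with the earlier work. The question goes back to
{\sc Kaimanovich and Vershik}~\cite{KV}. It was answered over trees by
{\sc Karlsson and Woess}~\cite{KarW}, and over $\Z^d$, $d\ge5$, by
{\sc Erschler}~\cite{Ers}, under moment conditions. {\sc Lyons and Peres}~\cite{LP} treated
finite lamp groups over all finitely generated groups, assuming finite entropy and bounded
lamp range. They also proved the conjecture of \cite{Sava} on bounded range walks over a
tree with a fixed end.

The strongest results known to us are those of {\sc Frisch and Silva}~\cite{FS}, where the
base is a countable group. Under finite entropy and (A1) they identify the Poisson boundary
with $\ei$ \textit{together with the Poisson boundary of} $(X_n)$ \cite[Theorem 1.3]{FS}.
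They remove the second component under (A2) and a finite first moment
\cite[Theorem 1.6]{FS}, and ask whether this can be done without the moment
\cite[Question 1.7]{FS}. Theorem \ref{thm:A} answers this in the affirmative, and covers
transitive graphs as well. As they point out, (A2) cannot be omitted: the walk might never
switch a lamp.

These results on lamplighters all require finite entropy. In infinite entropy, non-trivial
boundaries have been identified in few cases, such as the specially constructed measures of
{\sc Erschler and Kaimanovich}~\cite{EK} and the walks on free semigroups of
{\sc Forghani and Tiozzo}~\cite{FT}. To our knowledge, Theorem \ref{thm:B} is new even for
Switch-Walk-Switch walks on $\Z_2\wr\Z^d$. A theorem of {\sc Chawla and Frisch}~\cite{CF}
shows that finite entropy and locality cannot both be dropped; see Remark \ref{rem:sharp}.

\section{Basic Facts and Preliminaries}

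In this section we fix the notation, which mostly follows \cite{Sava}, and collect some
standard facts.

\paragraph{Lamplighter Random Walks.}
In the \textit{graph case}, $\G$ is an infinite, connected, locally finite graph with root
$o$, and $\Gamma$ is a closed transitive group of automorphisms. In the \textit{group case},
$\G=\Gamma$ is a countable group with identity $o$, acting on itself from the left.

Let $A$ be a countable group, and let $\mathcal C$ be the group of finitely supported
configurations $\eta:\G\to A$, with identity $\mathbf 0$. Put
$T_\gamma\eta(x)=\eta(\gamma^{-1}x)$. The group $\mathcal C\rtimes\Gamma$ acts transitively
on $A\wr\G=\mathcal C\times\G$ by
\[
(\phi,\gamma)(\eta,x)=(\phi\cdot T_\gamma\eta,\gamma x).
\]
A \textit{homogeneous random walk} is a Markov chain $Z_n=(\eta_n,X_n)$ on $A\wr\G$ whose
transition probabilities $p(\cdot,\cdot)$ are invariant under this action. All our walks are
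homogeneous and, unless stated otherwise, start at $\oo=(\mathbf0,o)$. The base walk $(X_n)$
is a Markov chain with $\Gamma$-invariant transition probabilities $p_\G$ and Green function
$G(x,y)=\sum_np_\G^{(n)}(x,y)$.

\begin{assumption}
We refer to the following conditions.
\begin{description}
\item[(A1)] Almost surely, for each $x\in\G$ the sequence $\eta_n(x)$ is eventually
constant. Its final value is $\ei(x)$.
\item[(A2)] There are $y\in\G$ and $\zeta\ne\zeta'$ in $\mathcal C$ such that each of
$(\zeta,y)$ and $(\zeta',y)$ is visited with positive probability.
\end{description}
\end{assumption}

Together they imply that $(X_n)$ is transient. Indeed, by (A2) some fixed lamp is changed
with a fixed positive probability within a bounded time after each visit of $(X_n)$ to $o$.

Let $\tail=\bigcap_n\sigma(Z_n,Z_{n+1},\dots)$ be the tail $\sigma$-algebra. The Poisson
boundary is given by the $\sigma$-algebra of shift-invariant events, which lies between
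$\sigma(\ei)$ and $\tail$. For both theorems we shall prove the formally stronger statement
\begin{equation}\label{eq:goal}
\tail=\sigma(\ei)\quad\text{up to null sets.}
\end{equation}

For each $x$ choose $\gamma_x\in\Gamma$ with $\gamma_xo=x$, and for $z=(\eta,x)$ put
$w_z=(\eta,\gamma_x)$, so that $w_z\oo=z$. We realize the walk as $Z_n=S_n\oo$, where
$S_n=w_{z_1}\cdots w_{z_n}$ and the $z_k$ are independent with law $p(\oo,\cdot)$. The shift
$\theta$ of the sequence $(z_k)$ is ergodic, and $Z_{k+j}=S_k(Z_j\circ\theta^k)$.

\paragraph{The Invariant Measure.}
Let $\Gamma_x$ be the stabilizer of $x$, and $m(x)=|\Gamma_xo|/|\Gamma_ox|$. In the group
case $m\equiv1$. The ratio $m(y)/m(x)$ is $\Gamma$-invariant. The mass transport principle
\cite[Section 8.2]{LPbook} says that a $\Gamma$-invariant kernel $\kappa\ge0$ on $\G$ with
row sums $\bar\kappa=\sum_x\kappa(y,x)$ satisfies
\begin{equation}\label{eq:mtp}
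\sum_y m(y)\kappa(y,x)=\bar\kappa\, m(x).
\end{equation}
In particular, $m(y)p_\G(y,x)/m(x)$ is a stochastic kernel in $(x,y)$. Its Green function
at $(y,o)$ is at most its value at $(o,o)$, which means that
\begin{equation}\label{eq:green}
G(o,y)\le G(o,o)\,m(y).
\end{equation}

\paragraph{Entropy.}
We write $H(\cdot\mid\cdot)$ and $I(\cdot\,;\cdot\mid\cdot)$ for conditional entropy and
mutual information. The walk has \textit{finite entropy} if $H(Z_1)<\infty$. In that case
Kingman's theorem gives (compare {\sc Kaimanovich and Woess}~\cite{KW})
\begin{equation}\label{eq:shannon}
-\tfrac1n\log p_\G^{(n)}(o,X_n)\to h\ \text{ almost surely},\qquad
h=\lim_n \tfrac1nH(X_n)=\inf_n \tfrac1nH(X_n).
\end{equation}

For a discrete random variable $Y$ and a $\sigma$-algebra $\F$, let $\pi(Y\mid\F)$ be the
value of $y\mapsto\P[Y=y\mid\F]$ at $y=Y$. If $Q$ is an $\F$-measurable random set with at
most $N$ elements, then
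\begin{equation}\label{eq:list}
\P[\,Y\in Q,\ \pi(Y\mid\F)\le t\,]\le Nt.
\end{equation}
For $\F\subset\F'$, the variable $\psi=\log\big(\pi(Y\mid\F')/\pi(Y\mid\F)\big)$ satisfies
$\E e^{-\psi}\le1$. Hence
\begin{equation}\label{eq:psi}
\E\psi^-\le1,\qquad \E\psi\in[0,\infty],\qquad \E\psi=0\ \text{ only if }\ \psi=0
\text{ almost surely.}
\end{equation}

\section{Maximality Criterion and Block Decomposition}

This section provides the two tools common to both theorems. Only (A1) is assumed. The first
tool is the sufficiency half of the conditional entropy criterion of
{\sc Kaimanovich}~\cite{Kai00}. We include the proof because we need it in infinite entropy.

\begin{proposition}\label{prop:crit}
If \eqref{eq:goal} fails, then there is $\delta>0$ such that almost surely, for all large $n$,
\[
\pi(Z_n\mid\ei)\le e^{-\delta n}\,\pi(Z_n\mid\tail)\le e^{-\delta n}.
\]
\end{proposition}

\begin{proof}
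Put $a=\pi(Z_1\mid\tail)$ and $b=\pi(Z_1\mid\ei)$. By reverse martingale convergence,
\[
\pi(Z_1,\dots,Z_n\mid\tail)=\lim_{N\to\infty}\prod_{k<n}
\frac{p(Z_k,Z_{k+1})\,p^{(N-k-1)}(Z_{k+1},Z_N)}{p^{(N-k)}(Z_k,Z_N)}
=\prod_{k<n}a\circ\theta^k,
\]
where the second equality uses homogeneity and the case $n=1$ of the first.
Given $z_1,\dots,z_k$, the configurations $\ei$ and $\ei\circ\theta^k$ determine each other,
so $\pi(Z_{k+1}\mid z_1,\dots,z_k,\ei)=b\circ\theta^k$. By the Markov property we may replace
$z_1,\dots,z_k$ here by $Z_1,\dots,Z_k$. Thus
$\pi(Z_1,\dots,Z_n\mid\ei)=\prod_{k<n}b\circ\theta^k$. Given $Z_n$, the earlier states are
independent of $\tail$. With $\psi=\log(a/b)$ we obtain
\[
\sum_{k<n}\psi\circ\theta^k
=\log\frac{\pi(Z_1,\dots,Z_n\mid\tail)}{\pi(Z_1,\dots,Z_n\mid\ei)}
=\log\frac{\pi(Z_n\mid\tail)}{\pi(Z_n\mid\ei)}.
\]
If $\psi=0$ almost surely, then the path has the same conditional law given $\tail$ as given
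$\ei$. Every $E\in\tail$ then satisfies $\mathbf 1_E=\P[E\mid\ei]$, which is \eqref{eq:goal}.
Otherwise $\E\psi\in(0,\infty]$ by \eqref{eq:psi}, and the ergodic theorem gives the claim.
\end{proof}

\paragraph{Blocks.}
Fix $L\ge1$ and a finite set $F\subset A\wr\G$. \textit{Block} $i\ge1$ is the part of the walk
between the times $(i-1)L$ and $iL$. It starts at $x_i=X_{(i-1)L}$, and its increment is
\[
g_i=(f_i,b_i)=w_{Z_{(i-1)L}}^{-1}Z_{iL}.
\]
The $g_i$ are independent copies of $Z_L$. Block $i$ multiplies the configuration by
$T_{\gamma_{x_i}}f_i$ and ends at $x_{i+1}=\gamma_{x_i}b_i$. Call it \textit{good} if
$g_i\in F$ and \textit{bad} otherwise, and put
\[
e_i=b_i\ \text{ if block $i$ is good},\qquad e_i=g_i\ \text{ if block $i$ is bad}.
\]
Recording a coarse trajectory together with the bad increments is the method of
{\sc Frisch and Silva}~\cite{FS}. The next lemma is a version of their argument.

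\begin{lemma}\label{lem:blocks}
$H(Z_{nL}\mid\ei,e_1,\dots,e_n)=o(n)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $V\subset\G$ be a finite set containing the supports of all configurations occurring in
$F$. For $i\le n$ let $Y_i=g_i$ if block $i$ is good and some lamp in $\gamma_{x_i}V$ changes
after time $nL$, and let $Y_i=*$ otherwise. Then $\P[Y_i\ne*]$ is at most the probability that
a lamp in $V$ changes after time $(n-i+1)L$. By (A1) this tends to $0$ as $n-i\to\infty$.
Since $Y_i\in F\cup\{*\}$, we get $\sum_{i\le n}H(Y_i)=o(n)$.

It remains to see that $\ei$ and $(e_i,Y_i)_{i\le n}$ determine $Z_{nL}$. They determine
$x_1,\dots,x_{n+1}$. If $x\in\gamma_{x_i}V$ for a good block $i\le n$ with $Y_i=*$, then
$\eta_{nL}(x)=\ei(x)$. For any other $x$, the lamp at $x$ is altered up to time $nL$ only by
blocks whose increments are known.
\end{proof}

\section{Poisson Boundary of LRW with Finite Entropy}

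Throughout this section $H(Z_1)<\infty$, and (A1) and (A2) hold. We construct from $\ei$ a
short list of candidates for $X_n$, and then pass from $X_n$ to $Z_n$ by Lemma \ref{lem:blocks}.

\subsection{Reading the Lamps in Random Order}

Let $U=(U_x)_{x\in\G}$ be independent uniform labels in $[0,1]$, independent of the walk.
Ordering a group by such labels is a known device in entropy theory, going back to
{\sc Kieffer}~\cite{Kie}. Let $\mathcal P_x$ be the $\sigma$-algebra generated by $U$ and the
restriction of $\ei$ to $\{y:U_y<U_x\}$. The \textit{surprise} at $x$ is
\[
\iota(x)=-\log\pi\big(\ei(x)\mid\mathcal P_x\big).
\]
We fix versions of these conditional laws which are probability vectors for all values of the
conditioning data. Then $\iota(x)$ is a function of $(U,\ei)$, defined for every configuration.

Take $\zeta,\zeta'$ from (A2), and let $D$ be a finite set containing all sites where they
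differ. In the graph case we choose a ball with centre $o$, and in the group case a symmetric
set. The sets $D_x=\gamma_xD$ depend equivariantly on $x$, and $u\in D_x$ if and only if
$x\in D_u$. Define
\[
\mathcal S=\{x\in\G:\ \iota(u)\ge\log2\ \text{ for some }u\in D_x\}.
\]

\begin{lemma}\label{lem:visible}
There is $c>0$ such that, for all $n$,
\[
\P[X_n\in\mathcal S\mid Z_0,\dots,Z_n]\ge c
\quad\text{and}\quad
\P[D_{X_n}\cap\supp(\ei)\ne\emptyset\mid Z_0,\dots,Z_n]\ge c .
\]
This does not require finite entropy.
\end{lemma}

\begin{proof}
Choose $r,r'$ and $c>0$ such that $p^{(r)}(\oo,(\zeta,y))$ and $p^{(r')}(\oo,(\zeta',y))$ are
at least $2c$. Condition on a past with $Z_n=(\eta,x)$. Let $\chi$ be the limit configuration
of a walk started at $(\mathbf0,\gamma_xy)$, independent of $U$. The conditional law of $\ei$
dominates $2c$ times the law of each of
\[
\eta\cdot T_{\gamma_x}\zeta\cdot\chi\qquad\text{and}\qquad\eta\cdot T_{\gamma_x}\zeta'\cdot\chi .
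\]
These two configurations differ exactly on a non-empty subset of $D_x$. Let $u$ be its point
with the smallest label. The two configurations give the same conditioning data at $u$, but
have different values there. One of these values has conditional probability at most $1/2$.
So, for all $(U,\chi)$ with distinct labels, $x\in\mathcal S$ for at least one of the two
configurations. Hence one of them has this property with probability at least $1/2$, which
gives the first bound. The second follows in the same way, since at least one of the two
configurations is non-trivial at $u$.
\end{proof}

Next we bound the size of $\mathcal S$. Let $\beta(y,x)$ be the information
$I(Z_1;\ei(x)\mid\mathcal P_x)$, computed for the walk started at $(\mathbf0,y)$. The kernel
$\beta$ is $\Gamma$-invariant. Starting at $(\eta,y)$ gives the same value, since this changes
$\ei$ by a fixed bijection at each site. The key property is
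\begin{equation}\label{eq:rows}
\sum_{x\in\G}\beta(y,x)\le H(Z_1).
\end{equation}
To see it, fix the value of $U$ and list a finite set of sites as $u_1,\dots,u_k$ by increasing
labels. The data given at $u_{j+1}$ include $\ei(u_j)$ and the data given at $u_j$. Therefore
the differences
$H(Z_1\mid\mathcal P_{u_j})-H(Z_1\mid\mathcal P_{u_j},\ei(u_j))$, computed for this value of
$U$, add up to at most $H(Z_1)$. Now average over $U$.

Put $\kappa(y,x)=\sum_{u\in D_x}\beta(y,u)$ and $\kappa(y,V)=\sum_{x\in V}\kappa(y,x)$. This
kernel is $\Gamma$-invariant, and by \eqref{eq:rows} its row sums satisfy
$\bar\kappa\le|D|\,H(Z_1)<\infty$.

\begin{lemma}\label{lem:sparse}
For all $V\subset\G$ and $t>0$,
\[
\P\big[\,|\mathcal S\cap V|>t^2\,\big]\le
\P\Big[\sum_{k\ge0}\kappa(X_k,V)>t\Big]+\frac1{t\log2}.
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the first $k$ with $\sum_{j\le k}\kappa(X_j,V)>t$, and let
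$\mathcal G_n=\sigma(Z_{k\wedge\tau}:k\le n)$. The chain rule for information and the Markov
property give, for every site $u$,
\[
I\big(\ei(u);\mathcal G_n\mid\mathcal P_u\big)=\E\sum_{k<n\wedge\tau}\beta(X_k,u).
\]
The left side is the expected relative entropy of the law of $\ei(u)$ given
$\mathcal P_u\vee\mathcal G_n$ with respect to its law given $\mathcal P_u$. By (A1), the events
$\{\tau=\infty,\ \ei(u)=a\}$ belong to $\bigvee_n\mathcal G_n$. By L\'evy's $0$--$1$ law, on
$\{\tau=\infty\}$ the first of the two laws converges to the point mass at $\ei(u)$. The relative
entropy of this point mass is $\iota(u)$. Relative entropy is non-negative and lower
semicontinuous, so Fatou's lemma yields
\[
\E[\iota(u);\ \tau=\infty]\le\E\sum_{k<\tau}\beta(X_k,u).
\]
Summing over $u\in D_x$ and $x\in V$, we find
\[
\log2\cdot\E\big[\,|\mathcal S\cap V|;\ \tau=\infty\,\big]\le\E\sum_{k<\tau}\kappa(X_k,V)\le t .
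\]
Markov's inequality completes the proof.
\end{proof}

\subsection{An Estimate for the Base Walk}

We now choose the sets to which Lemma \ref{lem:sparse} is applied. Measuring them by $m$
takes care of non-unimodular groups $\Gamma$.

\begin{lemma}\label{lem:base}
For every $\eps>0$ there are sets $V_n\subset\G$ with
\[
\liminf_{n\to\infty}\P[X_n\in V_n]\ge\frac12
\quad\text{and}\quad
\lim_{n\to\infty}\P\Big[\sum_{k\ge0}\kappa(X_k,V_n)>e^{\eps n}\Big]=0 .
\]
\end{lemma}

\begin{proof}
The variables $\xi_k=\log\big(m(X_k)/m(X_{k-1})\big)$ are independent and identically
distributed. Since $p_\G(o,x)\le1/|\Gamma_ox|\le m(x)$, we have $\E\xi_1^-\le H(X_1)<\infty$.
So $\ell=\E\xi_1\in(-\infty,\infty]$ exists. By \eqref{eq:shannon},
\[
\Theta_k=\log\frac{m(X_k)}{p_\G^{(k)}(o,X_k)}\qquad\text{satisfies}\qquad
\frac{\Theta_k}k\to h+\ell\quad\text{almost surely.}
\]
We shall take $V_n=\{x:\ m(x)\le e^{t_n}p_\G^{(n)}(o,x)\}$ for suitable $t_n$. Then
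$m(V_n)\le e^{t_n}$, and $X_n\in V_n$ means $\Theta_n\le t_n$.

\textit{Case $h+\ell\le0$.} Put $t_n=\eps n/2$. Then $\P[X_n\in V_n]\to1$. By \eqref{eq:green}
and \eqref{eq:mtp},
\[
\E\sum_k\kappa(X_k,V_n)=\sum_yG(o,y)\kappa(y,V_n)\le G(o,o)\,\bar\kappa\,e^{\eps n/2},
\]
and Markov's inequality applies.

\textit{Case $h+\ell>0$.} Let $\Xi_k=\sum_{j\le k}(1+|\xi_j|)$. Then $\Theta_k/\Xi_k$ converges
almost surely to a constant $\lambda\in(0,\infty)$. It equals $(h+\ell)/(1+\E|\xi_1|)$ if
$\ell<\infty$, and $1$ if $\ell=\infty$. Let $a_n$ be a median of $\Xi_n$, and put
$t_n=2\lambda a_n$. Then $\liminf\P[X_n\in V_n]\ge1/2$.

Since $\Xi_{n^2}$ is a sum of $n$ independent copies of $\Xi_n$, we have
$\P[\Xi_{n^2}\ge8a_n]\to1$. So with probability tending to $1$,
\[
\Theta_k\ge\lambda\,\Xi_k/2\ge\lambda k/4+t_n\quad\text{for all }k\ge n^2 .
\]
On the other hand, \eqref{eq:mtp} gives
\[
\E\big[\kappa(X_k,V_n);\ \Theta_k\ge\lambda k/4+t_n\big]
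\le e^{-\lambda k/4-t_n}\sum_ym(y)\kappa(y,V_n)\le\bar\kappa\,e^{-\lambda k/4}.
\]
Thus the terms with $k\ge n^2$ add up to at most $1$ with probability tending to $1$. The other
terms add up to at most $\bar\kappa n^2$.
\end{proof}

\subsection{The Poisson Boundary}

\begin{theorem}\label{thm:A}
Let $(Z_n)$ be a homogeneous random walk on $A\wr\G$ with finite entropy, which satisfies
(A1) and (A2). Then $(A^{\G},\nu_\infty)$ is the Poisson boundary of $(Z_n)$.
\end{theorem}

\begin{proof}
Suppose that \eqref{eq:goal} fails. Take $\delta$ from Proposition \ref{prop:crit} and $c$ from
Lemma \ref{lem:visible}. Put $\eps=\delta/4$ and take the sets $V_N$ of Lemma \ref{lem:base}.
Lemmas \ref{lem:visible}, \ref{lem:sparse} and \ref{lem:base} give
\begin{equation}\label{eq:position}
\liminf_{N\to\infty}\P\big[X_N\in\mathcal S\cap V_N,\ |\mathcal S\cap V_N|\le e^{2\eps N}\big]\ge c/2.
\end{equation}

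Now use blocks, and let $N=nL$. As $X_N$ is a function of $e_1,\dots,e_n$,
\[
H(e_1,\dots,e_n\mid X_N)=nH(e_1)-H(X_N)\le n\big(H(X_L)-Lh+H(e_1\mid b_1)\big).
\]
Choose $L$ with $H(X_L)-Lh\le c\eps L/8$. The term $H(e_1\mid b_1)$ is at most the entropy of
the variable obtained from $g_1$ by collapsing $F$ to one point. As $H(g_1)<\infty$, we can
choose $F$ so that it is at most $c\eps L/8$ as well. By Lemma \ref{lem:blocks},
$H(Z_N\mid X_N,\ei)\le c\eps N/4+o(N)$, whence
\begin{equation}\label{eq:lamps}
\P\big[\pi(Z_N\mid X_N,\ei)<e^{-\eps N}\big]\le c/4+o(1).
\end{equation}

If $|\mathcal S\cap V_N|\le e^{2\eps N}$, let $Q_N$ be the set of states $z=(\eta,x)$ with
$x\in\mathcal S\cap V_N$ and $\P[Z_N=z\mid X_N=x,\ei]\ge e^{-\eps N}$. Otherwise let
$Q_N=\emptyset$. This set is a function of $(U,\ei)$ and has at most $e^{3\eps N}$ elements.
By \eqref{eq:position} and \eqref{eq:lamps}, $\P[Z_N\in Q_N]\ge c/4-o(1)$ along the multiples
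of $L$. But $U$ is independent of the walk, so Proposition \ref{prop:crit} and \eqref{eq:list}
give $\P[Z_N\in Q_N]\le e^{(3\eps-\delta)N}+o(1)\to0$. This is a contradiction.
\end{proof}

In the setting of \cite{Sava} we obtain the following.

\begin{corollary}\label{cor:moment}
In the graph case, let $(Z_n)$ be an irreducible, homogeneous random walk with finite first
moment on the lamplighter graph $\Z_2\wr\G$, with $(X_n)$ transient. Then its Poisson boundary
is $(\Z_2^{\G},\nu_\infty)$.
\end{corollary}

\begin{proof}
Irreducibility gives (A2). On a graph of bounded degree, a finite first moment implies finite
entropy. Let $q(y,x)$ be the probability that a step from $y$ changes the lamp at $x$. The row
sums $\bar q$ are at most the first moment. By \eqref{eq:green} and \eqref{eq:mtp}, the lamp at
$x$ changes on average $\sum_yG(o,y)q(y,x)\le G(o,o)\,\bar q\,m(x)$ times. So (A1) holds.
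\end{proof}

If $(X_n)$ converges to a point $X_\infty$ of some boundary of $\G$, then $X_\infty$ is a
function of $\ei$ by \eqref{eq:goal}. So the corollary contains the main theorem of \cite{Sava}.

\section{Poisson Boundary of Local LRW}

In this section we are in the group case. The law $\mu$ of $X_1$ is arbitrary, apart from
transience, and $\mu^{j}$ denotes its $j$-th convolution power.

\begin{definition}
The walk $(Z_n)$ is \emph{local} if there are finite sets $D\subset\G$ and $A_0\subset A$ such
that, almost surely, $\supp(\eta_1)\subset D\cup X_1D$ and $\eta_1$ takes its values in $A_0$.
\end{definition}

\begin{theorem}\label{thm:B}
Let $\G$ be a countable group and $A$ a countable abelian group. Let $(Z_n)$ be a local
random walk on $A\wr\G$ which satisfies (A2), with $(X_n)$ transient. Then
$(A^{\G},\nu_\infty)$ is the Poisson boundary of $(Z_n)$.
\end{theorem}

Between the times $s$ and $t$, lamps change only in $R[s,t]=\bigcup_{s\le k\le t}X_kD$. So
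transience implies (A1). We enlarge $D$ so that it is symmetric, contains $o$, and, by
Lemma \ref{lem:visible},
\begin{equation}\label{eq:lit}
\P[X_nD\cap\supp(\ei)\ne\emptyset\mid Z_0,\dots,Z_n]\ge c>0 .
\end{equation}
This is the only use of (A2). The proof splits according to the growth of the non-decreasing
function
\[
v(k)=\min\big\{|V|:\ V\subset\G,\ \P[X_0,\dots,X_k\in V]\ge1/2\big\}.
\]
Theorem \ref{thm:B} follows from Propositions \ref{prop:fast} and \ref{prop:slow} below.

\subsection{Base Walks which Spread Fast}

When $v$ grows fast, we find times $n$ at which the path lies in a possibly enormous set that
contains only $O(n)$ lit lamps. We start with an estimate valid for every $\mu$.

\begin{lemma}\label{lem:conv}
Let $k,M\ge1$ be integers and $T=2kM$. For every finite $W\subset\G$,
\[
\sum_{T\le j<4T}\mu^j(W)\le4T\Big((7/8)^M+\frac{16|W|}{v(k)}\Big).
\]
\end{lemma}

\begin{proof}
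Let $\sigma=\frac1{2k}\sum_{j<2k}\mu^j$. We claim that $\sigma(B)>7/8$ implies $v(k)\le2|B|$.
Let $V$ be the set of all $x$ with $\sum_{j<k}\P_x[X_j\in B]\ge k/2$. Since
$\sum_x\P_x[X_j\in B]=|B|$, we have $|V|\le2|B|$. If the walk is outside $V$ at some time
$t\le k$, then on average it spends at least $k/2$ of the times $t,\dots,t+k-1$ outside $B$.
The expected total time outside $B$ before $2k$ is less than $k/4$. By the strong Markov property,
the walk stays in $V$ up to time $k$ with probability at least $1/2$. This proves the claim.

The set $B=\{x:\sigma(x)>2/v(k)\}$ has fewer than $v(k)/2$ elements, so $\sigma(B)\le7/8$.
Write $\sigma=\sigma_1+\sigma_2$, where $\sigma_1$ is the restriction to $B$. In
\[
\sigma^M=\sigma_1^M+\sum_{j<M}\sigma_1^j*\sigma_2*\sigma^{M-1-j},
\]
the first term has mass at most $(7/8)^M$. The sum is pointwise at most
$\sum_j(7/8)^j\cdot2/v(k)\le16/v(k)$. Hence
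$\mu^t*\sigma^M(W)\le(7/8)^M+16|W|/v(k)$ for every $t\ge0$. Finally, $\sigma^M$ is a convex
combination of powers $\mu^s$ with $s\le T$, so
$\sum_{T\le j<4T}\mu^j\le\sum_{t<4T}\mu^t*\sigma^M$.
\end{proof}

The next proof enumerates candidates for $Z_n$ from the lit lamps, in the spirit of
{\sc Erschler}~\cite{Ers} and {\sc Lyons and Peres}~\cite{LP}. It never specifies the order in
which the lamps were visited.

\begin{proposition}\label{prop:fast}
If $v(k)/k^6\to\infty$, then \eqref{eq:goal} holds.
\end{proposition}

\begin{proof}
There are infinitely many $n$ such that $v(k)/k^6\ge v(n)/n^6$ for all $k\ge n$. We consider
only such $n$. Choose $V$ with $|V|=v(n)$ as in the definition of $v(n)$, and put
\[
\Lambda=\supp(\ei)\cap VD,\qquad\Lambda_n=\Lambda\cap R[0,n].
\]
By \eqref{eq:lit}, with probability at least $c/2$,
\begin{equation}\label{eq:E0}
R[0,n]\subset VD\quad\text{and}\quad X_n\in\Lambda D.
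\end{equation}

\textit{Step 1. The set $\Lambda$ is small.} Apply Lemma \ref{lem:conv} with $k=2^in$ and
$M=2^i$ for $i\ge0$. Since $v(2^in)\ge64^iv(n)$,
\[
\E|\Lambda|\le|D|\sum_j\mu^j(VD^2)
\le|D|\Big(2n+\sum_{i\ge0}8\cdot4^in\big((7/8)^{2^i}+16|D|^2\,64^{-i}\big)\Big)=O(n).
\]
So there is an integer $C$, independent of $n$, such that with probability at least $1-c/10$,
\begin{equation}\label{eq:E1}
|\Lambda|\le Cn .
\end{equation}

\textit{Step 2. Past and future meet only near $X_n$.} Lemma \ref{lem:conv} with $k=M=2^i$
shows that $\sum_j(j+1)\mu^j(D^2)<\infty$. The probability that $X_sD$ meets $X_tD$ for some
$s\le n\le t$ with $t-s>J$ is at most $\sum_{j>J}(j+1)\mu^j(D^2)$. If this does not happen, then
$R[0,n]\cap R[n,\infty)\subset R[n,n+J]$. The laws of $X_n^{-1}R[n,n+J]$ and of
$\ei\circ\theta^n$ do not depend on $n$. Hence there are finite sets $D'\subset\G$ and
$K\subset A^{D'}$, independent of $n$, such that with probability at least $1-c/10$,
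\begin{equation}\label{eq:E2}
R[0,n]\cap R[n,\infty)\subset X_nD'\quad\text{and}\quad(\ei\circ\theta^n)|_{D'}\in K .
\end{equation}

\textit{Step 3. A short description of $\Lambda_n$.} Fix $\eps,\eps'\in(0,1)$ and an integer
$L\ge1/\eps$. Choose a finite symmetric set $B\ni o$ with $\P[R[0,L]\not\subset B]\le\eps'$.
For $0\le i<\lfloor n/L\rfloor$, call $R_i=R[iL,(i+1)L]$ \textit{tame} if $R_i\subset X_{iL}B$.
From each tame $R_i$ which meets $\Lambda$, pick a point $y_i\in R_i\cap\Lambda$. Then
$R_i\subset y_iB^2\subset X_{iL}B^3$. Let $Y$ be the set of these points, and let
$\Delta=\Lambda_n\bigtriangleup(\Lambda\cap YB^2)$.

A point of $\Lambda_n\setminus YB^2$ lies in some $R_i$ which is not tame, or in
$R[L\lfloor n/L\rfloor,n]$. A point of $(\Lambda\cap YB^2)\setminus\Lambda_n$ lies in
$X_{iL}B^3\cap R[n,\infty)$ for some $i$. By transience,
\[
\E|\Delta|\le\Big(\frac{\eps'n}L+1\Big)(L+1)|D|+\sum_{j\le n}\E\big|B^3\cap R[j,\infty)\big|
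\le2\eps'|D|n+o(n).
\]
If $\eps'$ is small enough and $n$ is large, then with probability at least $1-c/10$,
\begin{equation}\label{eq:E3}
\Lambda_n=(\Lambda\cap YB^2)\bigtriangleup\Delta,\qquad Y,\Delta\subset\Lambda,\qquad
|Y|,|\Delta|\le\eps n .
\end{equation}

\textit{Step 4. Counting.} The events \eqref{eq:E0}--\eqref{eq:E3} hold together with
probability at least $c/5$. In that case, off $X_nD'$ the configuration $\eta_n$ equals $\ei$ on
$\Lambda_n$ and is trivial elsewhere. On $X_nD'$ it is obtained from
$\ei=\eta_n\cdot T_{X_n}(\ei\circ\theta^n)$. So $Z_n$ is determined by $\ei$, a point of
$\Lambda D$, an element of $K$, and the sets $Y$ and $\Delta$. Let $Q_n$ consist of the states
obtained from all such choices if $|\Lambda|\le Cn$, and let $Q_n=\emptyset$ otherwise. Then
$Q_n$ is a function of $\ei$, and
\[
\P[Z_n\in Q_n]\ge c/5,\qquad|Q_n|\le Cn\,|D|\,|K|\,(eC/\eps)^{2\eps n}.
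\]
If \eqref{eq:goal} failed, we could choose $\eps$ with $2\eps\log(eC/\eps)<\delta$, because $C$
does not depend on $\eps$. This would contradict Proposition \ref{prop:crit} and \eqref{eq:list}.
\end{proof}

\subsection{Base Walks which Spread Slowly}

Now the base walk may be barely transient, so that its later parts return to the region of
the first $n$ steps very often. We do not try to recover $Z_n$. Instead we show that, given
$\ei$, the tail carries little information about the first block.

\begin{proposition}\label{prop:slow}
If $\liminf v(k)/k^6<\infty$, then \eqref{eq:goal} holds.
\end{proposition}

\begin{proof}
There are infinitely many $L$ with $v(L^2)\le L^{13}$. Take such an $L$, and a set $V_0$ which
realizes $v(L^2)$. If $X_0,\dots,X_{L^2}\in V_0$, then each of the $L$ independent pieces
$(X_{iL}^{-1}X_{iL+j})_{0\le j\le L}$, $0\le i<L$, lies in $V_0^{-1}V_0$. So a single piece does
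so with probability at least $2^{-1/L}\ge1-1/L$.

Put $V=DV_0^{-1}V_0D$. This set is symmetric, contains $o$, and has at most $|D|^2L^{26}$
elements. Since $A$ is abelian, $\eta_L$ takes its values in a set $A_L$ with at most
$(L+1)^{|A_0|}$ elements. We use blocks of length $L$, with
\[
F=\{(f,b):\ b\in V,\ \supp(f)\subset V,\ f\text{ has values in }A_L\}.
\]
A block is bad with probability at most $1/L$. Write $\mathbf e=(e_1,e_2,\dots)$. All entropies
of $g_i$ below are conditioned on $e_i$, so they are finite.

\smallskip
\textit{Step 1. We have $H(g_1\mid\ei,\mathbf e)\le H(g_1\mid\tail,e_1)$.}
By the chain rule, the independence of the blocks and Lemma \ref{lem:blocks},
\begin{align*}
nH(g_1\mid\ei,\mathbf e)&=H(g_1,\dots,g_n\mid\ei,\mathbf e)\\
&\le o(n)+\sum_{i\le n}H(g_i\mid g_1,\dots,g_{i-1},Z_{nL},e_i)
=o(n)+\sum_{j=1}^nH(g_1\mid Z_{jL},e_1).
\end{align*}
By the Markov property, conditioning here on $Z_{jL}$ is the same as conditioning on all $Z_k$
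with $k\ge jL$. So each term of the last sum is at most $H(g_1\mid\tail,e_1)$. Divide by $n$ and
let $n\to\infty$.

\smallskip
\textit{Step 2. The order of the blocks is irrelevant.}
Let the blocks deposit \textit{tokens}, with labels in the disjoint union $\Sigma=V\sqcup A_L$.
A good block $j$ puts one token, labelled $b_j$, at its starting point $x_j$. A bad block $j$
puts a token labelled $f_j(x_j^{-1}x)$ at each $x\in x_j\supp(f_j)$. Tokens do not show the index
$j$. Let $\mathsf M(x)$ be the multiset of labels at $x$. A block deposits on average at most
$C_0=1+2|D|$ tokens. A block can put a token at $x$ only if it visits $xD$, so
$\E|\mathsf M(x)|<\infty$ by transience.

We \textit{explore} the tokens as follows. If block $1$ is bad, we do nothing. Otherwise we start
a first-in first-out queue with $o$. At each stage we remove the first site $x$ and read
$\mathsf M(x)$. If it contains a token of a good block, we append those sites of $xV^2$ which
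have never been queued, using a fixed order of $V^2$. Let $\mathcal E$ be the finite or infinite
sequence of values read. It is a function of $\mathbf e$. Let $\mathcal E^r$ consist of its first
$r$ terms; these are read at sites of $V^{2r}$. We claim that
\begin{equation}\label{eq:explore}
H(g_1\mid\ei,\mathbf e)=H(g_1\mid\ei,e_1,\mathcal E)
=\lim_{r\to\infty}H(g_1\mid\ei,e_1,\mathcal E^r).
\end{equation}

The second equality is martingale convergence. For the first we may suppose that block $1$ is
good. Let $O$ be the union of the sets $x_jV$ over the good blocks whose token is read. It is
determined by $\mathcal E$, and all its sites are read. For any other good block $j$, the set
$x_jV$ is disjoint from $O$, since otherwise $x_j$ would have been queued. Given $\mathbf e$, the
$f_j$ of the good blocks are independent, and the law of $f_j$ depends only on $b_j$. Hence, given
$\mathbf e$, the pair $(g_1,\ei|_O)$ is independent of $\ei|_{\G\setminus O}$. Because $A$ is
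abelian, the conditional law of this pair depends only on $e_1$ and the tokens read. So the law of
$g_1$ given $(\ei,\mathbf e)$ is a function of $(\ei,e_1,\mathcal E)$. This proves
\eqref{eq:explore}.

\smallskip
\textit{Step 3. For every $r$, the information $J=I(g_1;\mathcal E^r\mid\ei,e_1)$ satisfies}
\begin{equation}\label{eq:J}
J\le C_0\big(1+\log(2|V|^2|\Sigma|)\big)=O(\log L).
\end{equation}
The idea is to explore from each block in turn and to pay for each site only once. Let
$\mathcal E_i=\mathcal E^r\circ\theta^{(i-1)L}$. This $i$-th exploration reads sites of
$x_iV^{2r}$, where it sees the tokens of the blocks $j\ge i$. The $\sigma$-algebras
$\F_i=\sigma(\ei,g_1,\dots,g_{i-1},e_i)$ increase, and $I(g_i;\mathcal E_i\mid\F_i)=J$ for all $i$.

Let $N_i$ list, in the order of reading, the full multisets $\mathsf M(x)$ at the sites read by the
$i$-th exploration and by no earlier one. The tokens of the blocks $j<i$ are known from $\F_i$.
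So from $\F_i$ and $N_{\le i}=(N_1,\dots,N_i)$ one can replay the first $i$ explorations. In
particular, these data determine $\mathcal E_i$. Put $h_i=H(N_i\mid N_{\le i-1},\F_i)$.

To bound $h_i$, let $\lambda=1/(2|V|^2)$, and give a multiset with $k$ labels the weight
$(1-\lambda)(\lambda/|\Sigma|)^k$. These weights add up to at most $1$. Given $N_{\le i-1}$ and
$\F_i$, the entries of $N_i$ read so far determine whether another entry follows. So the products
of the weights, over the possible values of $N_i$, also add up to at most $1$. By Gibbs'
inequality, $h_i$ is at most the expectation of minus the logarithm of this product.

Let $t_n$ be the number of tokens at the sites read by the first $n$ explorations. Each such site
lies in $xV^2$ for a read site $x$ which carries a token. So there are at most $|V|^2t_n$ such
sites. Since $-\log(1-\lambda)\le|V|^{-2}$, we obtain
\[
\sum_{i\le n}h_i\le\big(1+\log(2|V|^2|\Sigma|)\big)\,\E t_n .
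\]
The blocks $j\le n$ contribute at most $C_0n$ to $\E t_n$. The expected number of tokens put into
$x_iV^{2r}$ by the blocks $j>n$ is a tail of a convergent series, and tends to $0$ as
$n-i\to\infty$. Therefore $\E t_n\le C_0n+o(n)$.

Finally, put $\Psi_0=0$ and $\Psi_i=H(N_{\le i}\mid\F_{i+1})\le h_1+\dots+h_i<\infty$. As $g_i$ is
$\F_{i+1}$-measurable,
\[
J\le I(g_i;N_{\le i}\mid\F_i)=H(N_{\le i}\mid\F_i)-H(N_{\le i}\mid\F_i,g_i)\le\Psi_{i-1}+h_i-\Psi_i .
\]
Summing gives $nJ\le\sum_{i\le n}h_i$, and \eqref{eq:J} follows as $n\to\infty$.

\smallskip
\textit{Step 4. Conclusion.} Let
$\psi_L=\log\big(\pi(g_1\mid\tail,e_1)/\pi(g_1\mid\ei,e_1)\big)$. By Steps 1--3,
\[
\E\psi_L=H(g_1\mid\ei,e_1)-H(g_1\mid\tail,e_1)=O(\log L),
\]
and so $\E\psi_L^+=O(\log L)$ by \eqref{eq:psi}. Since $g_1=Z_L$ determines $e_1$,
\[
\log\frac{\pi(Z_L\mid\tail)}{\pi(Z_L\mid\ei)}\le\psi_L-\log\pi(e_1\mid\ei).
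\]
If block $1$ is good, then $e_1\in V$. By Markov's inequality and \eqref{eq:list}, for any fixed
$\delta>0$ the left side is at least $\delta L$ with probability at most
\[
O\Big(\frac{\log L}{L}\Big)+\frac1L+|V|e^{-\delta L/2}.
\]
This tends to $0$ along our sequence of $L$. By Proposition \ref{prop:crit}, \eqref{eq:goal} holds.
\end{proof}

\begin{remark}\label{rem:sharp}
Conditions (A1) and (A2) alone do not suffice. {\sc Chawla and Frisch}~\cite{CF} prove that an
irreducible walk on a countable group with an ICC quotient can be sampled along randomized stopping
times so that the new irreducible walk has strictly more bounded harmonic functions. Apply this to
simple random walk on $\Z_2\wr\Z^3$. The new walk has the same limit configuration, and Poisson
integrals over $(\Z_2^{\Z^3},\nu_\infty)$ are harmonic for the original walk. So this space is not
the Poisson boundary of the new walk.
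\end{remark}

\subsection{Application to Exchangeable Events}

An event is \textit{exchangeable} if it is invariant under all finite permutations of the sequence
$(X_0,X_1,\dots)$. {\sc Kaimanovich}~\cite{Kai91} asked when the exchangeable $\sigma$-algebra of a
transient chain is generated by the \textit{occupation numbers} $|\{n:X_n=x\}|$.
{\sc James and Peres}~\cite{JP} proved this for chains with infinitely many cutpoints. The analogous
statement for the numbers of transitions, conjectured by Diaconis and Freedman, was proved for all
transient chains by {\sc Halberstam and Hutchcroft}~\cite{HH}. For random walks on groups,
Kaimanovich's question has the following answer.

\begin{corollary}\label{cor:exch}
For every transient random walk on a countable group, started at $o$, the occupation numbers
generate the exchangeable $\sigma$-algebra up to null sets.
\end{corollary}

\begin{proof}
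Take $A=\Z$ and $\eta_n(x)=|\{k<n:X_k=x\}|$. This is a local walk, and $\ei$ is the family of
occupation numbers. Inequality \eqref{eq:lit} holds with $c=1$, so (A2) is not needed, and
Propositions \ref{prop:fast} and \ref{prop:slow} give \eqref{eq:goal}. For each $n$, an exchangeable
event depends only on $\eta_n$ and $X_n,X_{n+1},\dots$, so it lies in $\tail$. Conversely, the
occupation numbers are invariant under finite permutations.
\end{proof}

\section{Open Problems on LRW}

We close with three questions which the methods above leave open.

\medskip\noindent
\textbf{Question 1:} Does Theorem \ref{thm:B} hold for non-abelian $A$, and over all transitive
graphs? Commutativity was used only in Proposition \ref{prop:slow}.

\medskip\noindent
\textbf{Question 2:} For finite $A$, can locality in Theorem \ref{thm:B} be weakened to
$\E|\supp(\eta_1)|<\infty$?

\medskip\noindent
\textbf{Question 3:} What is the Poisson boundary when the entropy is finite and $(X_n)$ is
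transient, but the lamps do not stabilize? This problem is raised in \cite{FS}.

\end{document}
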